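\documentclass[11pt,fleqn]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\e}{{\varepsilon}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cG}{{\mathcal G}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Analyticity of the blow-up set]{Analyticity of the blow-up set for the semilinear heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study nonnegative solutions of $\partial_tu-\Delta u=u^p$ in $\R^n$, with $p$ Sobolev subcritical, which blow up in finite time and are not constant in space. We prove that the blow-up set is a real-analytic hypersurface outside a closed set of Hausdorff dimension at most $n-2$, which is countable if $n=2$. No nondegeneracy is assumed. We also show that the nondegenerate blow-up manifolds of any codimension, known to be $C^2$ from the works of Zaag and of Ghoul, Nguyen and Zaag, are analytic.
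\end{abstract}

\maketitle

\section{Introduction}

In $\R^n$, $n\geq 2$, let $u(t,X)$ be the solution of the semilinear heat equation
\begin{equation}\label{eq:heat}
\partial_t u-\Delta u=u^p,\qquad p>1,\quad (n-2)p<n+2,
\end{equation}
with a nonnegative initial datum in $L^\infty(\R^n)$. We assume that $u$ blows up at a finite time $T$ and is not constant in space. Its blow-up set $S$ is the closed set of points $a$ such that $u$ is unbounded in every neighborhood of $(T,a)$.

Let $\beta=1/(p-1)$, $\kappa=\beta^\beta$ and $q=p\beta$. The positive solutions of the ODE $y'=y^p$ are the functions $\Phi(t,g)=\kappa(g-t)^{-\beta}$. We define $h(t,X)$ and $v(t,X)$ by
\[
u=\Phi(t,T+h)=\kappa v^{-\beta},\qquad v=T-t+h .
\]
We use three classical facts, which we state in terms of $h$ and $\tau=T-t$. First, by \cite{GK87,GMS04} and parabolic regularity,
\begin{equation}\label{eq:typeI}
u+\tau|\Delta u|\leq C\tau^{-\beta}\qquad\text{in }[T/2,T)\times\R^n.
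\end{equation}
Second, by \cite{GK89}, for $a\in S$ we have, as $t\to T$,
\begin{equation}\label{eq:GK}
\tau^{-1}h(t,a+\sqrt\tau\,\xi)\to 0\qquad\text{locally uniformly in }\xi\in\R^n .
\end{equation}
This convergence is uniform for $a$ in compact subsets of $S$. Indeed the Giga--Kohn energy centered at $a$ is continuous in $a$ and decreases to the energy of the constant $\kappa$. By Dini's theorem, a limit of rescalings with varying centers is then a bounded nonnegative self-similar solution with that energy, and its profile is $\kappa$ by \cite{GK85}.

Third, by \cite{Vel92,Vel93a} (see also \cite{FK92,FL93}), for each $a\in S$ there are an even integer $m\geq2$ and a nonzero homogeneous polynomial $P\geq 0$ of degree $m$ such that
\begin{equation}\label{eq:profile}
\tau^{-1}h(t,a+\sigma(\tau)\xi)\to P(\xi)\qquad\text{locally uniformly in }\xi\in\R^n .
\end{equation}
Here $\sigma(\tau)=\tau^{1/m}$ if $m\geq4$. If $m=2$, then $\sigma(\tau)=\sqrt{\tau|\ln\tau|}$ and, after a rotation, $P=\frac1{4q}(\xi_1^2+\dots+\xi_\ell^2)$ with $1\leq\ell\leq n$. We call $m$ the \emph{order} of $a$, $P$ its \emph{profile}, and the linear space
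\[
\mathcal A=\{\xi\in\R^n\colon P(\xi+\cdot)=P\}
\]
its \emph{axis}. We denote by $S_m$ the set of blow-up points of order at least $m$, so that $S_2=S$.

In one dimension $S$ is discrete \cite{CM89}. In higher dimensions it can be a finite set \cite{Mer92} or a sphere \cite{GK89}, and its regularity is a long-standing question. Vel\'azquez \cite{Vel93b} proved that $S$ has locally finite $(n-1)$-dimensional Hausdorff measure. Further regularity has been obtained near points of order two, under the assumption that $S$ contains a continuum of the same dimension as the axis. In that setting Zaag proved that $S$ is a $C^1$ manifold \cite{Zaa02a} and, in codimension one, that it is $C^{1,\alpha}$ \cite{Zaa02b} and then $C^2$ \cite{Zaa06}. Ghoul, Nguyen and Zaag \cite{GNZ17} extended the $C^2$ regularity to higher codimension. At points of order $m\geq4$ in the plane, Merle and Zaag \cite{MZ22} found constraints on the way a sequence of blow-up points can approach its limit. To our knowledge, $C^\infty$ regularity was open even in Zaag's setting, and it was not known whether a planar blow-up set can be a Cantor set.

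Here we answer these questions. A \emph{tangent set} of a set $E$ at $a$ is a limit, in the local Hausdorff sense, of $(E-a)/s_i$ for some $s_i\to0$. We begin with a preparatory result, valid at every blow-up point.

\begin{theorem}\label{t:axis}
Let $a\in S$ have order $m$. There is $\mu>0$ such that, along the times $t_j=T-e^{-\mu j}$, the functions in \eqref{eq:profile} extend holomorphically to a fixed neighborhood of $0$ in $\C^n$ and converge there to $P$. Every tangent set of $S_m$ at $a$ is contained in the axis of $a$.
\end{theorem}

For $m=2$ the last assertion is due to Vel\'azquez \cite{Vel92}, and for $m\geq4$ it is close to arguments in \cite{KRZ11,MZ22}. The first main theorem describes what happens along the axis.

\begin{theorem}\label{t:dich}
Let $a\in S$ have order $m$, profile $P$ and axis $\mathcal A$. Assume that $k=\dim\mathcal A\geq1$ and that $P>0$ outside $\mathcal A$. Then one of the following holds.
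\begin{enumerate}
\item[(i)] Near $a$, the set $S$ is a real-analytic submanifold of dimension $k$, tangent to $\mathcal A$ at $a$.
\item[(ii)] Each tangent set of $S_m$ at $a$ is contained in $\{\xi\in\mathcal A\colon Q(\xi)=0\}$ for some nonzero homogeneous polynomial $Q$ on $\mathcal A$.
\end{enumerate}
\end{theorem}

The assumption on $P$ always holds if $m=2$ or if $k=n-1$. When $k=1$, alternative (ii) means that $a$ is isolated in $S_m$. The following is therefore a special case.

\begin{corollary}\label{c:two}
Let $a\in S$ have order two and an axis of dimension $k\geq1$. If $S$ contains a $k$-dimensional $C^1$ submanifold through $a$, then $S$ is a real-analytic submanifold near $a$. If $k=1$, then either $a$ is isolated in $S$, or $S$ coincides near $a$ with an analytic arc having $a$ in its interior.
\end{corollary}

Thus the manifolds of \cite{Zaa02a,Zaa02b,Zaa06,GNZ17} are analytic. In the plane, a compact blow-up set whose points all have order two is a finite disjoint union of points and closed analytic curves.

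The second main theorem makes no assumption on the profiles.

\begin{theorem}\label{t:global}
Let $\Sigma$ be the set of points of $S$ near which $S$ is a real-analytic hypersurface. The closed set $S\setminus\Sigma$ has Hausdorff dimension at most $n-2$. If $n=2$ it is at most countable.
\end{theorem}

The bound is attained by a planar solution with one blow-up point, viewed as a function on $\R^n$. It follows that no blow-up set has dimension strictly between $n-2$ and $n-1$, and that no planar blow-up set is a Cantor set. We do not construct new examples; in particular we do not decide whether an ellipse can be a blow-up set.

The main idea comes from the work of Kowalczyk and Lamy \cite{KL22} on the Ginzburg--Landau heat flow, which builds on \cite{Che04}. They compare the solution with $\Phi(t,g)$, where $\Phi$ is the flow of the reaction term and $g$ varies slowly. Diffusion is treated as an error, and the vortices are located from the zeros of $g$. (For the ODE behavior of blow-up solutions see \cite{MZ98,FI10}.) In our problem the blow-up points are the zeros of $h$ at time $T$, and diffusion is negligible at the scale $\sigma(\tau)\gg\sqrt\tau$. These zeros are degenerate, so we carry out the comparison in a complex domain. There the diffusive error is controlled by Cauchy's estimates, and the order of vanishing by Hadamard's three circles theorem.

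Theorem~\ref{t:axis} is proved in Section~\ref{s:ext}, Theorem~\ref{t:dich} in Sections~\ref{s:axis} and~\ref{s:uc}, and Theorem~\ref{t:global} in Section~\ref{s:dim}. The letters $c,C$ denote positive constants which may depend on $u$ and on the point under study. We write $A\lesssim B$ for $A\leq CB$, and $A\asymp B$ for $A\lesssim B\lesssim A$.

\section{Holomorphic extension of $h$: proof of Theorem~\ref{t:axis}}\label{s:ext}

In terms of $h$, equation \eqref{eq:heat} reads
\begin{equation}\label{eq:h}
\partial_th=\Delta h-q\,\frac{\nabla h\cdot\nabla h}{T-t+h}.
\end{equation}
For holomorphic functions, derivatives are complex derivatives and the dot product is bilinear. In $\C^d$, for any $d$, we denote by $B_r$ the ball of radius $r$ about $0$, and we set
\[
D_r=\{Z\colon|\re Z|+100\,|\im Z|<r\},\qquad\text{so that } B_{r/101}\subset D_r\subset B_r .
\]
Domains of this shape, and the deformation of contours used below, are familiar from the theory of reachable states for the heat equation \cite{DE18,SW22}.

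Let $n=k+\ell$ and $x_0\in\C^k$. Let $\varphi\colon\R^\ell\to(0,\infty)$ be $\frac1{100}$-Lipschitz, and let $\gamma\colon x_0+D_r\to\C^\ell$ be holomorphic with $|\nabla\gamma|\leq\frac1{100}$. Set
\begin{align*}
&\cO=\{(x,\eta)\in D_r\colon|\im\eta|<\varphi(\re\eta)\},\\
&\Gamma(x,\eta)=(x_0+x,\ \gamma(x_0+x)+\eta).
\end{align*}
We call $\Omega=\Gamma(\cO)$ a \emph{lens}, and $\Omega^0=\Gamma(\cO\cap\R^n)$ its \emph{base}. The lens is \emph{real} if $x_0$ is real and $\gamma$ is real at real points; then $\Omega^0=\Omega\cap\R^n$. We allow $\ell=0$, in which case $\Omega=x_0+D_r$. For $f$ bounded and holomorphic in $\Omega$, let
\[
\cG_tf(Z)=\int_{\Omega^0}G_t(Z-Z')f(Z')\,dZ',\qquad G_t(Z)=(4\pi t)^{-n/2}e^{-Z\cdot Z/4t}.
\]

\begin{lemma}\label{l:step}
There is $\mu\in(0,\frac14]$, depending only on $u$, with the following property. Let $t_*=T-\tau\in[T/2,T)$, let $\Omega$ be a lens, and let $v_*$ be holomorphic in an open set $\Omega^+\supset\Omega$. Assume that, with $u_*=\kappa v_*^{-\beta}$,
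\[
\re v_*\geq\tau/2\quad\text{and}\quad\tau|\Delta u_*|\leq|u_*|\qquad\text{in }\Omega^+ .
\]
Assume also that, whenever $Z\in\Omega$ and $|v_*(Z)|>2\tau$, the ball with center $Z$ and radius $\beta\sqrt\tau\ln(|v_*(Z)|/\tau)$ lies in $\Omega^+$, and $|v_*|\geq|v_*(Z)|/2$ in that ball.
\begin{enumerate}
\item[(a)] For $t_*\leq t\leq t_*+\mu\tau$, the equation
\begin{equation}\label{eq:duhamel}
\hat u(t)=u_*+\int_{t_*}^t\cG_{t-s}\big(\Delta u_*+\hat u(s)^p\big)\,ds
\end{equation}
has a unique continuous solution, holomorphic in $\Omega$, with $|\hat u/u_*-1|\leq\frac12$. It is the limit of the Picard iterates and it solves \eqref{eq:heat}.
\item[(b)] If $\Omega$ is real and $u_*=u(t_*)$ in $\Omega^+\cap\R^n$, then for the same times $u(t)$ extends to a holomorphic solution in $\Omega$, with $|u/u_*-1|\leq\frac12$.
\end{enumerate}
\end{lemma}

Here $\hat u^p$ means $\beta\hat u/\hat v$, where $\hat v=v_*(\hat u/u_*)^{1-p}$ with the principal branch.

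\begin{proof}[Proof of Lemma~\ref{l:step}]
Let $Z=\Gamma(X+iY)\in\Omega$, with $Y=(Y_1,Y_2)\in\R^k\times\R^\ell$. Define $\chi=(\chi_1,\chi_2)$ by
\[
\chi_l(X')=Y_l\Big(1-\frac{|X'-X|}{100|Y_l|}\Big)_+,\qquad\chi_l=0\ \text{ if }Y_l=0.
\]
We have
\[
|\chi(X')|\leq\Big(|Y|-\frac{|X'-X|}{100}\Big)_+,\qquad|\chi_2(X')|\leq\Big(|Y_2|-\frac{|X'-X|}{100}\Big)_+ .
\]
So $\chi$ has compact support in $\{|X'|<r\}$, and $X'+is\chi(X')\in\cO$ for $|X'|<r$ and $0\leq s\leq1$. By Stokes' theorem we may replace $\Omega^0$, in the definition of $\cG_tf(Z)$, by the contour $Z'=\Gamma(X'+i\chi(X'))$. On this contour $|Z-Z'-(X-X')|\leq|X-X'|/30$, hence
\[
|G_t(Z-Z')|\lesssim t^{-n/2}e^{-|X-X'|^2/8t}.
\]
It follows that
\begin{equation}\label{eq:kernel}
|\cG_tf(Z)|\lesssim\sup_{Z'\in\Omega}|f(Z')|\,e^{-|Z-Z'|/\sqrt\tau}\qquad\text{for }0<t\leq\tau .
\end{equation}
The function $\cG_tf$ is entire and solves the heat equation. As $t\to0$ it tends to $f$ on $\Omega^0$, by rescaling the Gaussian integral. By \eqref{eq:kernel} and Vitali's theorem it tends to $f$ locally uniformly in $\Omega$.

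Next we claim that
\begin{equation}\label{eq:tempered}
|u_*(Z')|+\tau|\Delta u_*(Z')|\lesssim|u_*(Z)|\,e^{|Z-Z'|/\sqrt\tau}\qquad\text{for }Z,Z'\in\Omega .
\end{equation}
The left side is $\lesssim\tau^{-\beta}$. This suffices if $|v_*(Z)|\leq2\tau$, or if $Z'$ lies outside the ball in the statement. Inside that ball the left side is at most $2^{1+\beta}|u_*(Z)|$, and the claim is proved.

By \eqref{eq:kernel}, \eqref{eq:tempered} and $|v_*|\geq\tau/2$, on the set $|\hat u/u_*-1|\leq\frac12$ the integral in \eqref{eq:duhamel} has size $O(\mu)$ and Lipschitz constant $O(\mu)$ for the norm $\sup|\cdot/u_*|$. For small $\mu$ we obtain a unique fixed point. Cauchy's estimates allow us to differentiate under the integral, so it solves \eqref{eq:heat}.

In case (b), the same argument and \eqref{eq:typeI} give \eqref{eq:tempered} for all $Z'\in\R^n$, with $u_*=u(t_*)$ there. Since $u^p\lesssim u/\tau$ on our time interval, we have $u(t)\lesssim e^{(t-t_*)\Delta}u_*$, and so
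\[
\tau\,u(t,X')^p\lesssim|u_*(Z)|\,e^{|Z-X'|/\sqrt\tau}\qquad\text{for }Z\in\Omega,\ X'\in\R^n.
\]
If $Z=\Gamma(X+iY)$ and $X'\in\R^n\setminus\Omega^0$, then $|Z-\Gamma(X)|\leq2|Y|$, while $|\Gamma(X)-X'|\geq\frac12(r-|X|)\geq50|Y|$. So the Gaussian bound holds again, and the holomorphic function
\[
F(t,Z)=\int_{t_*}^t\int_{\R^n\setminus\Omega^0}G_{t-s}(Z-X')\big(\Delta u_*+u(s)^p\big)(X')\,dX'\,ds
\]
satisfies $|F|\lesssim\mu|u_*|$ in $\Omega$. We can therefore solve \eqref{eq:duhamel} with $F$ added to the right side. On $\Omega^0$ the solution is real, and it satisfies the same integral equation as $u$. By Gronwall's lemma it equals $u$ there.
\end{proof}

In both cases let $\hat h=\hat v-(T-t)$ correspond to the holomorphic solution, and let $h_*=v_*-\tau$. Suppose that $\Omega$ contains a ball with center $Z$ and radius $d\geq\sqrt\tau$, in which $|v_*|\asymp|v_*(Z)|$. Then $|\hat v|\asymp|v_*(Z)|$ in that ball. Cauchy's estimates and \eqref{eq:h} give, in the ball of radius $d/2$,
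\begin{equation}\label{eq:first}
|\hat h(t)-h_*|\lesssim\frac{\tau}{d^2}\,|v_*(Z)| .
\end{equation}
This is the precise sense in which the solution follows the ODE. Inserting \eqref{eq:first} into \eqref{eq:h} and using Cauchy's estimates once more, we find at $Z$
\begin{equation}\label{eq:second}
\hat h(t)-h_*=\int_{T-t}^\tau\Big(\Delta h_*-q\frac{\nabla h_*\cdot\nabla h_*}{s+h_*}\Big)ds+O\Big(\frac{\tau^2}{d^4}|v_*(Z)|\Big).
\end{equation}

From now on
\[
\tau_j=e^{-\mu j},\qquad t_j=T-\tau_j,\qquad h_j=h(t_j),\qquad v_j=\tau_j+h_j .
\]
Since $t_{j+1}-t_j\leq\mu\tau_j$, Lemma~\ref{l:step} takes us from $t_j$ to $t_{j+1}$.

\begin{lemma}\label{l:parabolic}
For every $R>0$, the function $\tau_j^{-1}h_j(a+\sqrt{\tau_j}\,\cdot)$ extends holomorphically to $D_R$ for large $j$, and tends to $0$ uniformly there. This is uniform for $a$ in compact subsets of $S$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:parabolic}]
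By \eqref{eq:GK}, on a fixed parabolic cylinder the rescaled solutions take values in a compact subset of $(0,\infty)$, where $u^p$ is analytic. Interior analyticity in space \cite{Fri58} gives uniformly bounded holomorphic extensions to a fixed neighborhood of $0$. With \eqref{eq:GK} and Vitali's theorem, this proves the lemma for small $R$.

If the lemma holds for $R$ and $R'<R$, then Lemma~\ref{l:step}(b) applies for large $j$ with $\Omega=\Omega^+=a+D_{R'\sqrt{\tau_j}}$. So $h_{j+1}/\tau_{j+1}$ is bounded there. By Vitali's theorem the lemma holds for all radii less than $e^{\mu/2}R$, and we iterate.
\end{proof}

To reach larger scales we use a variant of Simon's three annulus argument \cite{Sim85}. Fix $\Lambda>1$ and $\delta>0$. For a vector-valued holomorphic function $F$ on $D_1$, write $\|F\|=\sup_{D_1}|F|$, and let $T_NF$ be its Taylor polynomial of degree $N$ at $0$. A \emph{chain with errors $\omega_j$} is a sequence of such functions $F_j$ and of ratios $\lambda_j\in(0,1]$ with
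\begin{align*}
&\|F_j\|\leq\delta,\qquad|F_j(0)|\leq\omega_j,\qquad\|F_{j+1}-\Lambda F_j(\lambda_j\,\cdot)\|\leq\omega_j,\\
&\text{and either }\lambda_j\geq1-\omega_j\text{ or }\|F_{j+1}\|=\delta .
\end{align*}
A chain is \emph{exact} if its errors vanish. Limit points are taken for locally uniform convergence in $D_1$.

\begin{lemma}\label{l:chain}
\begin{enumerate}
\item[(a)] Given $N\geq1$ and $\alpha>0$, there is $\omega>0$ such that every chain with errors at most $\omega$ and $\|T_NF_0\|\geq\alpha$ satisfies $\|T_NF_j\|\geq\delta/2$ for all large $j$.
\item[(b)] If $\omega_j\to0$, then $\liminf\lambda_j>0$, and $\lambda_j\to1$ along every subsequence on which $F_j\to0$.
\item[(c)] If $\omega_j\to0$ and $\lambda_j\not\to1$, there is $N\geq1$ such that $\lambda_j\to\Lambda^{-1/N}$ and every limit point of $(F_j)$ is a nonzero homogeneous polynomial of degree $N$.
\end{enumerate}
\end{lemma}

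\begin{proof}[Proof of Lemma~\ref{l:chain}]
A sequence of chains whose errors tend to $0$ has a subsequence converging to an exact chain. Indeed, if the limit of $\lambda_j$ is less than $1$, then $F_{j+1}$ converges uniformly in $D_1$. So $\|F_{j+1}\|=\delta$ passes to the limit, and the limit of $\lambda_j$ is positive because $F_j(0)\to0$. In an exact chain, $F_j=0$ forces $\lambda_j=1$. This proves (b).

An exact chain has the form $F_j=\Lambda^jF_0(s_j\,\cdot)$ with $s_j=\lambda_0\cdots\lambda_{j-1}$. If $\|T_NF_0\|\geq\alpha$, then
\[
\alpha\Lambda^js_j^N\lesssim\|T_NF_j\|\lesssim1 ,
\]
with constants depending on $N$. Hence $s_j\to0$, and for large $j$
\begin{equation}\label{eq:exactchain}
\|F_j-T_NF_j\|\lesssim\Lambda^js_j^{N+1}\leq C_{N,\alpha}\Lambda^{-j/N}.
\end{equation}
Also $\|F_j\|=\delta$ as soon as $s_j<1$: once the norm has reached $\delta$, the next ratio cannot be $1$. So there is $J=J(N,\alpha)$ with $\|T_NF_j\|\geq3\delta/4$ for $j\geq J$.

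We may assume $\alpha\leq\delta/2$. By compactness, a chain as in (a) satisfies $\|T_NF_j\|\geq\delta/2$ for $J\leq j\leq2J$ if $\omega$ is small. Iterating gives (a).

In case (c) there is a nonzero limit point, by (b). Let $N$ be the least order of vanishing at $0$ of such a limit point. By (a), every limit point $F$ satisfies $\|T_NF\|\geq\delta/2$, and $T_NF$ is homogeneous by minimality of $N$. For each $j$, $F$ is the $j$-th term of an exact chain made of limit points. So $F=T_NF$ by \eqref{eq:exactchain}, and $\|F\|=\delta$. Comparing two consecutive terms gives $\Lambda\lambda_j^N\to1$.
\end{proof}

We now attach a chain to a point $a\in S$. Suppose that $h_j$ is holomorphic with $|h_j|\leq\tau_j/2$ in $a+D_{\rho_j}$, that $j$ is large, and that $\theta_j=(\sqrt{\tau_j}/\rho_j)^{1/2}$ is small. By Cauchy's estimates, Lemma~\ref{l:step}(b) applies in $a+D_{(1-\theta_j/2)\rho_j}$. Then \eqref{eq:first} gives
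\[
|h_{j+1}-h_j|\lesssim\theta_j^2\tau_j\qquad\text{in }a+D_{(1-\theta_j)\rho_j}.
\]
Let $\rho_{j+1}$ be the largest $\rho\leq(1-\theta_j)\rho_j$ such that $|h_{j+1}|\leq\tau_{j+1}/2$ in $a+D_\rho$. By Lemma~\ref{l:parabolic},
\[
\frac{\rho_{j+1}}{\sqrt{\tau_{j+1}}}\geq\min\Big(e^{\mu/4}\frac{\rho_j}{\sqrt{\tau_j}},\,R_j\Big),
\]
where $R_j\to\infty$ locally uniformly in $a\in S$. So the construction can be started, it continues forever, and $\theta_j\to0$. The functions $F_j=\tau_j^{-1}h_j(a+\rho_j\,\cdot)$ form a chain with $\Lambda=e^\mu$, $\delta=\frac12$, $\lambda_j=\rho_{j+1}/\rho_j$ and errors tending to $0$. All the errors are small, locally uniformly in $a$, if the initial values of $j$ and $1/\theta_j$ are large.

Let $m$ and $P$ be the order and profile of $a$, and $\sigma_j=\sigma(\tau_j)$. We claim that $\rho_j\asymp\sigma_j$ for large $j$. The upper bound follows from \eqref{eq:profile}, since $P$ is unbounded. If $\rho_j/\sigma_j\to0$ along a subsequence, then $F_j\to0$ along it by \eqref{eq:profile} and Vitali's theorem, and so $\lambda_j\to1$. Thus, for large $j$, the ratio $\rho_j/\sigma_j$ grows by a factor at least $e^{\mu/2m}$ whenever it is below a fixed constant. As $\liminf\lambda_j>0$, the claim follows.

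By Vitali's theorem, $\tau_j^{-1}h_j(a+\sigma_j\,\cdot)\to P$ in a complex neighborhood of $0$. This is the first assertion of Theorem~\ref{t:axis}. For the same reason, every limit point of $(F_j)$ is a multiple of $P$.

\begin{lemma}\label{l:order}
Let $(a_i)$ be a bounded sequence in $S_m$, and let $j_i\to\infty$ and $s_i/\sqrt{\tau_{j_i}}\to\infty$. If the functions $\tau_{j_i}^{-1}h_{j_i}(a_i+s_i\,\cdot)$ are holomorphic and converge to $H$ in a complex neighborhood of $0$, then $T_{m-1}H=0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:order}]
By \eqref{eq:GK}, $H(0)=0$. So for a small $c>0$ and large $i$ we can start the above chain at the point $a_i$, the index $j_i$ and the radius $cs_i$. If $T_{m-1}H\neq0$, then Lemma~\ref{l:chain}(a) applies to this chain when $i$ is large, and its limit points satisfy $T_{m-1}F\neq0$. But they are multiples of the profile of $a_i$, which is homogeneous of degree at least $m$.
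\end{proof}

Finally let $a_i\in S_m$, $s_i\to0$ and $(a_i-a)/s_i\to\xi$. Choose $j_i$ so that, along a subsequence, $s_i/\sigma_{j_i}$ tends to a small $c>0$. Lemma~\ref{l:order}, applied at the scale $\sigma_{j_i}$, shows that $P(c\xi+\cdot)$ has no terms of degree less than $m$. So $P(c\xi+\cdot)=P$ and $\xi\in\mathcal A$. This completes the proof of Theorem~\ref{t:axis}.

\section{Zeros of $h$ along the axis: proof of Theorem~\ref{t:dich}}\label{s:axis}

We take $a=0$ and write $X=(x,y)\in\R^k\times\R^\ell$, with $\mathcal A=\{y=0\}$ and $P=P(y)>0$ for $y\neq0$. We will follow the solution in a complex neighborhood of a graph $y=\gamma_j(x)$, for as long as it stays close to the profile $P$ in the $y$ variables.

Fix $c_0\in(0,\frac1{200})$ so small that $\re P(\zeta)\gtrsim|\zeta|^m$ for $|\im\zeta|\leq2c_0|\re\zeta|$, and let
\[
\cC=\Big\{\zeta\in\C^\ell\colon|\im\zeta|<c_0|\re\zeta|+\sqrt{1+c_0|\re\zeta|}\Big\}\supset B_1 .
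\]
We multiply $\sigma_j$ by a small constant, and $P$ by the $m$-th power of that constant, so that
\begin{equation}\label{eq:P}
|P|\leq\tfrac14\ \text{ in }B_1,\qquad\re P(\zeta)\geq c|\zeta|^m-\tfrac14\ \text{ in }\cC .
\end{equation}
We set
\[
\e_j=\frac{\tau_j}{\sigma_j^2},\qquad d_j(\eta)=\sqrt{\sigma_j(\sigma_j+|\eta|)},\qquad
\psi(s)=\begin{cases}s^m&\text{if }m\geq4,\\ s^2/|\ln s|&\text{if }m=2.\end{cases}
\]
Then $\psi(\sigma_j)\asymp\tau_j$ and $\sigma_{j+1}/\sigma_j=e^{-\mu/m}+O(\e_j)$. The sequence $\e_j$ decays exponentially if $m\geq4$, and $\e_j\asymp1/j$ if $m=2$. Let $\bar\sigma_j=(\sigma_j+\sigma_{j+1})/2$. The square root in the definition of $\cC$ leaves room in the inclusions
\begin{equation}\label{eq:room}
\sigma_{j+1}\cC\subset\bar\sigma_j\cC\subset\sigma_j\cC :
\end{equation}
a ball of radius $c\,d_j(\eta)$ about a point $\eta$ of one of these sets lies in the next one.

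We first observe that
\begin{equation}\label{eq:start}
\tau_j^{-1}h_j(\sigma_j\,\cdot)\to P\qquad\text{locally uniformly near }\C^k\times\overline\cC .
\end{equation}
By Theorem~\ref{t:axis} the convergence holds in $\cO=D_R\cap(\C^k\times\cC)$ for small $R$. If it holds in $\cO$, then Lemma~\ref{l:step}(b) applies in $s\sigma_j\cO$ for any $s<1$ and large $j$. By \eqref{eq:first}, $\tau_j^{-1}h_{j+1}(\sigma_j\,\cdot)\to P$ in $\cO$. So the convergence in \eqref{eq:start} holds in $e^{\mu/m}\cO$, and we iterate.

\subsection*{Tubes}

The map $e\mapsto e\cdot\nabla P$ is injective on $\R^\ell$. Hence there is a linear function $\Pi H\in\C^\ell$ of the Taylor coefficients of degree $m-1$ of $H$ at $0$, with real coefficients, such that $\Pi(e\cdot\nabla P)=e$. Then $\Pi P(\xi+\cdot)=\xi$. By Cauchy's estimates, if $\delta_1>0$ is small and $|H-P|\leq3\delta_1$ in $B_{3/4}$, then
\begin{equation}\label{eq:Pi}
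\xi\mapsto\Pi H(\xi+\cdot)-\xi\quad\text{is $\tfrac12$-Lipschitz and bounded by $\tfrac14$ on }\overline B_{1/2}.
\end{equation}
So $\Pi H(\xi+\cdot)=0$ has exactly one solution in $\overline B_{1/2}$. It satisfies $|\xi|\leq2|\Pi H|$ and depends holomorphically on parameters.

A \emph{tube at step $j$} consists of a convex open set $U_j\subset\C^k$, an open set $V_j$ with
\[
U_j\times B_{\sigma_j}\subset V_j\subset U_j\times\sigma_j\cC,
\]
a holomorphic map $\gamma_j\colon U_j\to\C^\ell$, and a holomorphic function $h_j$ on $\Gamma_j(V_j)$, where $\Gamma_j(x,\eta)=(x,\gamma_j(x)+\eta)$. We require that
\[
H_j(x,\zeta)=\tau_j^{-1}h_j(x,\gamma_j(x)+\sigma_j\zeta)\qquad\text{satisfy}\qquad\Pi H_j(x,\cdot)=0 .
\]
In this definition $h_j$ need not be an extension of $h(t_j)$; that freedom is used in Section~\ref{s:uc}. We still write $v_j=\tau_j+h_j$.

The Taylor coefficients $c_\alpha(x)$ of $H_j(x,\cdot)$ with $|\alpha|<m$ are the unstable quantities. We collect them in a holomorphic function $f_j$ with a single growth factor $\Lambda=e^{\mu(m-1)!}$:
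\[
f_j=\big(c_\alpha^{\,m!/(m-|\alpha|)}\big)_{|\alpha|<m}\ \text{ if }m\geq4,\qquad
f_j=H_j(\cdot,0)+\frac{\ell}{2q\mu j}\ \text{ if }m=2 .
\]
The tube is \emph{good} if
\begin{align}
&|f_j|\leq\delta\quad\text{and}\quad|\nabla\gamma_j|\leq\delta\qquad\text{in }U_j,\label{eq:G1}\\
&|H_j-P|\leq\delta_1\qquad\text{in }U_j\times B_1,\label{eq:G2}\\
&\re v_j\geq\frac{\tau_j}2\quad\text{and}\quad\frac1{C_*}\leq\frac{|v_j(\Gamma_j(x,\eta))|}{\psi(\sigma_j+|\eta|)}\leq C_*\qquad\text{for }(x,\eta)\in V_j.\label{eq:G3}
\end{align}

The constants are chosen in this order: $\delta_1$ small and $C_*$ large, depending on $P$; then $\delta$ small; then a large radius $R_0$; then a large initial index $j_0$. Unless stated otherwise, implicit constants in this section do not depend on $\delta$, $R_0$ or $j_0$.

For $r>0$ let
\[
V_j(r)=\big(D_r\cap(\C^k\times\sigma_j\cC)\big)\cup\big(D_r\times B_{\sigma_j}\big),
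\]
where the first $D_r$ lies in $\C^n$ and the second in $\C^k$. By \eqref{eq:start} and \eqref{eq:Pi}, for each fixed $R$ and large $j$, the function $h(t_j)$ defines a tube with $U_j=D_{R\sigma_j}$ and $V_j=V_j(R\sigma_j)$. It satisfies
\begin{equation}\label{eq:initial}
\sup_{D_{R\sigma_j}}\Big(\frac{|\gamma_j|}{\sigma_j}+|\nabla\gamma_j|+|f_j|+\sup_{B_1}|H_j-P|\Big)\to0\qquad\text{as }j\to\infty,
\end{equation}
and it is good for large $j$, by \eqref{eq:P}. The \emph{initial tube} is the one with $j=j_0$ and $R=R_0$.

\subsection*{Passing from one step to the next}

Consider a good tube at step $j\geq j_0$, and a lens built on $\gamma_j$. Suppose that each point $\Gamma_j(x,\eta)$ of the lens is the center of a ball of radius $c\,d_j(\eta)$ contained in $\Gamma_j(V_j)$. By \eqref{eq:G3}, $|v_j|$ varies by a bounded factor in such a ball. Moreover
\[
\frac{d_j(\eta)}{\sqrt{\tau_j}}=\e_j^{-1/2}\Big(1+\frac{|\eta|}{\sigma_j}\Big)^{1/2},\qquad
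\frac{|v_j|}{\tau_j}\lesssim\Big(1+\frac{|\eta|}{\sigma_j}\Big)^{m+1}.
\]
By Cauchy's estimates, the assumptions of Lemma~\ref{l:step} hold, with $\Omega^+$ the union of the balls of half that radius. We will use this in two ways, so we record what they have in common.

Let $w_j>0$ satisfy $\theta_j:=\sigma_j/w_j\leq R_0^{-1/2}$. Let $U'_{j+1}$, $V'_{j+1}$ be sets as in the definition of a tube at step $j+1$. Assume that, for a fixed small $c_1>0$,
\[
V^+=\{(x+x',\eta+\eta')\colon(x,\eta)\in V'_{j+1},\ |x'|<c_1w_j,\ |\eta'|<c_1d_j(\eta)\}
\]
is contained in $V_j$. A \emph{successor} of $h_j$ is a holomorphic function $h_{j+1}$ on $\Gamma_j(V^+)$ which obeys \eqref{eq:first} and \eqref{eq:second} in the following form: at $\Gamma_j(x,\eta)$,
\begin{align}
&|h_{j+1}-h_j|\lesssim\tau_j\,d_j(\eta)^{-2}|v_j|,\label{eq:S1}\\
&h_{j+1}-h_j=\int_{\tau_{j+1}}^{\tau_j}\Big(\Delta h_j-q\frac{\nabla h_j\cdot\nabla h_j}{s+h_j}\Big)ds+O(\tau_j\e_j^2)\quad\text{if }|\eta|<\sigma_j .\label{eq:S2}
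\end{align}

Given a successor and $x\in U'_{j+1}+B_{c_1w_j}$, we have
\[
\tau_j^{-1}h_{j+1}(x,\gamma_j(x)+\sigma_j\zeta)=(H_j+I_j)(x,\zeta),\qquad I_j=O(\e_j),
\]
for $|\zeta|<\sigma_{j+1}/\sigma_j+c_1$. By \eqref{eq:Pi} there is a holomorphic $\xi_j(x)=O(\e_j)$ with $\Pi(H_j+I_j)(x,\xi_j+\cdot)=0$. Setting $\gamma_{j+1}=\gamma_j+\sigma_j\xi_j$, we obtain a tube on $U'_{j+1}$, $V'_{j+1}$, with $\Gamma_{j+1}(V'_{j+1})\subset\Gamma_j(V^+)$ and
\begin{equation}\label{eq:Hnext}
H_{j+1}(x,\zeta)=e^\mu(H_j+I_j)\Big(x,\ \xi_j(x)+\frac{\sigma_{j+1}}{\sigma_j}\zeta\Big).
\end{equation}
For $x\in U'_{j+1}$ and $\zeta\in B_1$, Cauchy's estimates give
\begin{align}
&|\gamma_{j+1}-\gamma_j|\lesssim\e_j\sigma_j,\qquad|\nabla\gamma_{j+1}-\nabla\gamma_j|\lesssim\e_j\theta_j,\label{eq:gamma}\\
&H_{j+1}(x,\zeta)=e^\mu H_j(x,e^{-\mu/m}\zeta)+O(\e_j),\label{eq:Hrec}\\
&|f_{j+1}-\Lambda f_j|\lesssim\e_j .\label{eq:frec}
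\end{align}
In particular $|H_{j+1}-P|\leq3\delta_1$. We then restrict this tube to smaller sets $U_{j+1}$, $V_{j+1}$. The next lemma shows that only \eqref{eq:G1} has to be checked.

\begin{lemma}\label{l:trap}
Consider tubes at the steps $j_0,\dots,J$, starting from the initial tube, each obtained from the previous one by taking a successor and restricting. If the tubes before step $J$ are good and the last one satisfies \eqref{eq:G1}, then the last one is good.

If moreover $\theta_j\leq C_1e^{-j/C_1}$ for $j_0\leq j<J$, then
\begin{equation}\label{eq:summable}
|f_{j+1}-\Lambda f_j|\leq C_2\,j^{-3/2}\qquad\text{in }U_{j+1},\quad j_0\leq j<J,
\end{equation}
where $C_2$ depends on $C_1$ and $j_0$, but not on $J$ or on the tubes.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:trap}]
Fix $x\in U_J$; it belongs to all the earlier sets $U_j$. We write $o(1)$ for quantities which tend to $0$ as $j_0\to\infty$, uniformly in $J$.

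\emph{Proof of \eqref{eq:G2}.} Let $M_j$ be the supremum over $B_1$ of $|H_j-T_mH_j|$, with the Taylor polynomial taken in $\zeta$. By \eqref{eq:Hrec} and the Schwarz lemma, $M_{j+1}\leq e^{-\mu/m}M_j+C\e_j$. So
\begin{equation}\label{eq:M}
M_j\leq o(1)\,e^{-\mu(j-j_0)/m}+C/j .
\end{equation}
The terms of $H_J$ of degree less than $m$ are $O(\delta^{1/m!})+o(1)$, by \eqref{eq:G1}. The term of degree $m$ changes by $O(\e_j)$ at each step. If $m\geq4$ then $\sum_{j\geq j_0}\e_j=o(1)$, and \eqref{eq:G2} follows.

Let now $m=2$. Then $P=c_P\,\zeta\cdot\zeta$ with $c_P\e_j=1/(4q\mu j)$, and $\Pi H_j=0$ means that $H_j$ has no linear term. Write
\[
T_2H_j=b_j+c_P\,\zeta\cdot A_j\zeta,\qquad g_j=I+\nabla\gamma_j\nabla\gamma_j^{T},
\]
where $A_j$ and $g_j$ are symmetric $\ell\times\ell$ matrices. By Cauchy's estimates, each $x$-derivative of $H_j$ or of $\nabla\gamma_j$ costs a factor $C/w_j$. So \eqref{eq:S2} and the chain rule give, for $|\zeta|\leq\frac12$,
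\[
I_j=\e_j\int_{e^{-\mu}}^1\Big(\tr(g_jD_\zeta^2H_j)-q\frac{\nabla_\zeta H_j\cdot g_j\nabla_\zeta H_j}{s+H_j}\Big)ds+O\big(\e_j(\e_j+\theta_j)\big).
\]
We insert this into \eqref{eq:Hnext}. Since $\nabla_\zeta H_j(x,0)=0$, the shift by $\xi_j$ changes the constant term by $O(\e_j^2)$. It changes the quadratic term by $O(\e_j(\e_j+M_j))$. Also $e^\mu\sigma_{j+1}^2/\sigma_j^2=(j+1)/j$. With $E_j=j^{-1}+\theta_j+M_j+|b_j|$, we obtain
\begin{align}
b_{j+1}&=e^\mu b_j+\frac{e^\mu-1}{2q\mu j}\tr(g_jA_j)+O\Big(\frac1{j^2}+\frac{\theta_j}j\Big),\label{eq:b}\\
A_{j+1}&=\frac{j+1}j\Big(A_j-\frac1jA_jg_jA_j+O\Big(\frac{E_j}j\Big)\Big).\nonumber
\end{align}
For $j<J$ the matrix $A_j$ is close to $I$, and inverting the last relation gives
\begin{equation}\label{eq:A}
(j+1)A_{j+1}^{-1}=jA_j^{-1}+g_j+O(E_j).
\end{equation}
So $A_J^{-1}$ is a weighted mean of $A_{j_0}^{-1}$ and of the matrices $g_j+O(E_j)$. Hence $|A_J-I|\lesssim\delta+R_0^{-1/2}+o(1)$, and \eqref{eq:G2} follows.

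\emph{Proof of \eqref{eq:G3}.} Let $(x,\eta)\in V_J$ and $Z=\Gamma_J(x,\eta)$. If $|\eta|\leq\sigma_J/2$, then \eqref{eq:G3} follows from \eqref{eq:G2} and \eqref{eq:P}. Otherwise let $i<J$ be the last index with $|\eta|\leq\sigma_i/2$, or $i=j_0$ if there is none. Then $\zeta=\eta/\sigma_i$ satisfies $|\zeta|\geq\frac14$, and $\psi(|\eta|)\asymp\tau_i|\zeta|^m$.

For $j<J$ we have $Z=\Gamma_j(x,\eta_j)$, with $|\eta_j-\eta|\lesssim\e_j\sigma_j$ by \eqref{eq:gamma}. By \eqref{eq:G2}, or by \eqref{eq:start} if $i=j_0$,
\[
|h_i(Z)-\tau_iP(\zeta)|\leq2\delta_1\tau_i .
\]
After step $i$ the value at $Z$ hardly changes. Indeed \eqref{eq:S1}, and \eqref{eq:G3} at the earlier steps, give
\[
|h_J(Z)-h_i(Z)|\lesssim\psi(|\eta|)\sum_{j\geq i}\frac{\tau_j}{\sigma_j\sigma_i}\lesssim\e_i\tau_i|\zeta|^m .
\]
Therefore
\[
|v_J(Z)-\tau_J-\tau_iP(\zeta)|\leq\big(2\cdot4^m\delta_1+o(1)\big)\tau_i|\zeta|^m .
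\]
Since $\eta/\sigma_J\in\cC$ and $(\sigma_J/\sigma_i)^m=\tau_J/\tau_i+O(\e_i)$, \eqref{eq:P} gives
\[
\tau_i\re P(\zeta)\geq(c-o(1))\,\tau_i|\zeta|^m-\tau_J/4 .
\]
For small $\delta_1$ we conclude that $\re v_J(Z)\geq\frac34\tau_J+\frac c2\tau_i|\zeta|^m$ and $|v_J(Z)|\leq C\tau_i|\zeta|^m$. These constants do not depend on $C_*$, so \eqref{eq:G3} holds.

\emph{Proof of \eqref{eq:summable}.} For $m\geq4$ this is contained in \eqref{eq:frec}. Let $m=2$ and $x\in U_{j+1}$, and allow constants to depend on $C_1$ and $j_0$. Reading \eqref{eq:b} backwards gives $|b_l|\lesssim e^{-\mu(j-l)}+1/l$ for $l\leq j$. Together with \eqref{eq:M}, this yields $\sum_{l\leq j}E_l\lesssim\ln j$. By \eqref{eq:gamma}, $|g_l-g_j|\lesssim e^{-l/C_1}$. Summing \eqref{eq:A} we find $jA_j^{-1}=jg_j+O(\ln j)$, so that
\[
\tr(g_jA_j)=\ell+O(j^{-1}\ln j).
\]
Now \eqref{eq:b} gives $f_{j+1}-e^\mu f_j=O(j^{-2}\ln j)$.
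\end{proof}

\subsection*{The tubes of the solution}

We construct good tubes in which $h_j$ extends $h(t_j)$, $\gamma_j$ is real at real points, and
\[
U_j=D_{r_j},\qquad V_j=V_j(r_j),\qquad r_j\geq R_0\sigma_j .
\]
We start from the initial tube. Given the tube at step $j$, let
\[
w_j=\sqrt{\sigma_jr_j},\qquad U'_{j+1}=D_{r_j-w_j},\qquad V'_{j+1}=V_{j+1}(r_j-w_j).
\]
Note that $\theta_j=w_j/r_j=\sqrt{\sigma_j/r_j}$ and that $d_j(\eta)\leq2w_j$ in $V_j$. By \eqref{eq:room}, Lemma~\ref{l:step}(b) applies to the real lens
\[
\Gamma_j\big(D_{r_j-w_j/2}\cap(\C^k\times\bar\sigma_j\cC)\big).
\]
This lens contains a ball of radius $c\,d_j(\eta)$ about each point of $\Gamma_j(V^+)$. By \eqref{eq:first} and \eqref{eq:second}, the extension of $h(t_{j+1})$ is a successor of $h_j$. Let $r_{j+1}$ be the largest $r\leq r_j-w_j$ such that $|f_{j+1}|\leq\delta$ in $D_r$.

By induction and the uniqueness in \eqref{eq:Pi}, the germs of $\gamma_{j+1}$ and $f_{j+1}$ at $0$ are those in \eqref{eq:initial}. Hence
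\[
\frac{r_{j+1}}{\sigma_{j+1}}\geq\min\Big(e^{\mu/2m}\frac{r_j}{\sigma_j},\,R_j\Big),\qquad\text{where }R_0\leq R_j\to\infty .
\]
It remains to bound $\nabla\gamma_{j+1}$ in $D_{r_{j+1}}$. By \eqref{eq:initial}, \eqref{eq:gamma} and the Schwarz lemma applied to each difference $\nabla\gamma_{l+1}-\nabla\gamma_l$,
\[
|\nabla\gamma_{j+1}-\nabla\gamma_{j+1}(0)|\leq o(1)+C\e_{j_0}\sum_{l=j_0}^j\theta_l\,\frac{r_{j+1}}{r_l}.
\]
Group the indices $l$ according to the dyadic size of $r_l/r_{j+1}$. In each group $\theta_l\leq1$ decays geometrically, so the whole sum is bounded. As $\nabla\gamma_{j+1}(0)=o(1)$, we get $|\nabla\gamma_{j+1}|\leq\delta/2$ for large $j_0$. By Lemma~\ref{l:trap} the new tube is good.

The construction thus continues forever, and $\theta_j\to0$. By \eqref{eq:initial} and \eqref{eq:frec}, the functions $F_j=f_j(r_j\,\cdot)$ form a chain with ratios $r_{j+1}/r_j$ and errors tending to $0$. There are two cases.

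\emph{First case: $r_{j+1}/r_j\not\to1$.} Then Lemma~\ref{l:chain}(c) applies. Consider a tangent set of $S_m$, obtained along scales $s_i\to0$, and choose $j_i$ with $r_{j_i}\asymp s_i$. Along a subsequence, $s_i/r_{j_i+l}$ and $F_{j_i+l}$ converge for every $l\in\mathbb Z$. The limits of the $F_{j_i+l}$ are nonzero homogeneous polynomials and form an exact chain. So they are all multiples of one polynomial $Q$.

Let $a_i=(x_i,y_i)\in S_m$ with $a_i/s_i\to\xi$. By Theorem~\ref{t:axis}, $\xi=(x,0)$. Take $j=j_i-l$ with $l$ fixed and large. Then $|a_i|\leq r_j/4$, so $a_i=\Gamma_j(x_i,\eta_i)$ with $(x_i,\eta_i)\in V_j$. By \eqref{eq:GK} and \eqref{eq:G3}, $|\eta_i|\lesssim\sigma_j$. In view of \eqref{eq:gamma}, after increasing $l$ we have $|\eta_i|\leq\sigma_j/2$.

Along a further subsequence, $\eta_i/\sigma_j\to\zeta$ and $H_j(x_i,\cdot)\to H$, and $\tau_j^{-1}h_j(a_i+\sigma_j\,\cdot)$ converges near $0$. By Lemma~\ref{l:order}, $H$ vanishes to order $m$ at $\zeta$. In particular $\Pi H(\zeta+\cdot)=0=\Pi H$, and $\zeta=0$ by \eqref{eq:Pi}. So $T_{m-1}H=0$, which means that $f_j(x_i)\to0$. Hence $Q(x)=0$. Taking a nonzero component of $Q$, we obtain alternative (ii).

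\emph{Second case: $r_{j+1}/r_j\to1$.} Here we use the following unique continuation property, proved in the next section.

\begin{proposition}\label{p:uc}
If $r_{j+1}/r_j\to1$, then $r_*=\inf_jr_j$ is positive.
\end{proposition}

By \eqref{eq:gamma}, the maps $\gamma_j$ converge in $D_{r_*}$ to a holomorphic map $\gamma$, with $|\gamma-\gamma_j|\lesssim\e_j\sigma_j$. It is real at real points, and $\gamma(0)=0$, $\nabla\gamma(0)=0$ by \eqref{eq:initial}. Let $(x,y)\in\R^n$ be close to $0$. If $y=\gamma(x)$, then \eqref{eq:G3} shows that $v(t_j,x,y)\to0$, so $(x,y)\in S$. If $y\neq\gamma(x)$, it shows that $v(t_j,x,y)$ stays away from $0$, so $(x,y)\notin S$ by \eqref{eq:GK}. Near the origin, $S$ is therefore the graph of $\gamma$. This is alternative (i), and Theorem~\ref{t:dich} follows.

\section{Unique continuation along the axis: proof of Proposition~\ref{p:uc}}\label{s:uc}

The functions $\Lambda^{-j}f_j$ hardly depend on $j$, and we would like to apply the three circles theorem to them. That theorem is not available for the sets $D_r$, while Lemma~\ref{l:step}(b) needs their corners at the real boundary. We will therefore build a second family of tubes, over sets to which the three circles theorem applies. These tubes do not come from an exact solution, but they remain extremely close to $u$ for a long time.

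Call $W\subset\C^d$ a \emph{body of size $r$} if it is open and convex and $B_{r/101}\subset W\subset B_r$. Let $\mathbb D$ be the unit disc. For $0<\rho\leq1$ we consider the sublevel sets of the Lempert function \cite{Lem81},
\[
W[\rho]=\{\phi(z)\colon\phi\colon\mathbb D\to W\text{ holomorphic},\ \phi(0)=0,\ |z|<\rho\}.
\]

\begin{lemma}\label{l:body}
Let $W$ be a body of size $r$, and $0<\nu\leq\frac12$. The following hold, with absolute constants.
\begin{enumerate}
\item[(a)] $W[\rho]$ is a body of size $\rho r$, and $W[e^{-\nu}\rho]\subset(1-c\nu)W[\rho]$.
\item[(b)] $(1-\nu)W\subset W[1-c\nu^C]$.
\item[(c)] If $f\not\equiv0$ is bounded and holomorphic in $W[\rho]$, then $\ln\sup_{W[e^s]}|f|$ is a convex function of $s\leq\ln\rho$.
\item[(d)] If $f$ is holomorphic, $|f|\leq1$ in $W$ and $|f|\leq\epsilon\leq1$ in $W\cap\R^d$, then $|f|\leq\epsilon^{c\nu^C}$ in $(1-\nu)W$.
\end{enumerate}
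\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:body}]
(a) Two points of $W[\rho]$ can be written as $\phi_1(z)$ and $\phi_2(z)$ with the same $z$, so $W[\rho]$ is convex. Linear discs and the Schwarz lemma give $B_{\rho r/101}\subset W[\rho]\subset B_{\rho r}$. If a real linear form $L$ is less than $1$ on $W$, Harnack's inequality gives $1-L(\phi(z))\geq(1-|z|)/2$. So $\phi(e^{-\nu}\,\cdot)/(1-c\nu)$ takes values in $W$. This proves the inclusion, which also shows that $W[\rho]$ is open.

(b) Let $0\neq x\in(1-\nu)W$. For $0\leq s\leq1$, the convex planar domain $\{z\colon zx\in W\}$ contains the disc with center $s$ and radius $(1-s(1-\nu))/101$. So the hyperbolic distance from $0$ to $1$ in this domain is at most $C\ln(1/\nu)$. Its Riemann map provides the required $\phi$.

(c) Apply the three circles theorem to each $f\circ\phi$, and take the supremum over $\phi$.

(d) If $|x|<r/404$, the two constants theorem applied to $z\mapsto f(\re x+z\im x)$ in the upper half of $\{|z|<3\}$ gives $|f(x)|\leq\epsilon^c$. So $|f|\leq\epsilon^c$ in $W[1/404]$. By (c), $|f|\leq\epsilon^{c(1-\rho)}$ in $W[\rho]$, and we conclude with (b).
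\end{proof}

Assume now that $r_{j+1}/r_j\to1$, and let $L_j=\ln(1/r_j)$. Then $L_j=o(j)$, so $\theta_j$ decays exponentially. From here on, constants may depend on everything fixed in Section~\ref{s:axis}. They do not depend on the large integer $i$ which we now introduce, and $o(1)$ refers to $i\to\infty$. Let
\[
W=D_{r_i}\subset\C^k,\qquad\nu=i^{-6},\qquad\tilde w_j=\sqrt{\sigma_j}.
\]
For $i\leq j\leq2i^4$ we construct good tubes, marked with a tilde, with
\[
\tilde U_j=W[\rho_j],\qquad\tilde V_j=\tilde U_j\times(D_{\tilde w_j}\cap\sigma_j\cC),
\]
such that
\begin{equation}\label{eq:lower}
\rho_j\geq\rho_j^*:=\frac{r_{j+1}}{101\,r_i}\,e^{-2\nu(j-i+1)} .
\end{equation}
At step $i$ we take $\rho_i=e^{-\nu}$ and restrict the tube of the solution. This is possible by Lemma~\ref{l:body}(a), since $\tilde w_i\ll\nu r_i$.

Given the tube at step $j$, let $\tilde U'_{j+1}=W[e^{-\nu}\rho_j]$, and let $\tilde V'_{j+1}$ be the corresponding product set. By \eqref{eq:lower}, $\nu\rho_jr_i\gtrsim j^{-6}r_{j+1}\gg\tilde w_j$. So Lemma~\ref{l:body}(a) gives $\tilde U'_{j+1}+B_{2\tilde w_j}\subset\tilde U_j$. For each $x_0\in\tilde U'_{j+1}+B_{\tilde w_j}$ we apply Lemma~\ref{l:step}(a), with $v_*=\tilde v_j$, in the lens
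\[
\tilde\Gamma_j\Big((x_0,0)+\big(D_{(\tilde w_j+\tilde w_{j+1})/2}\cap(\C^k\times\bar\sigma_j\cC)\big)\Big).
\]
We obtain a solution $\hat u^{x_0}$ and the corresponding function $\hat h^{x_0}$. We keep only its values on the central slice:
\[
\tilde h_{j+1}(x_0,y)=\hat h^{x_0}(t_{j+1},x_0,y).
\]
In the coordinates $(x-x_0,\eta)$ the lens does not depend on $x_0$, and the Picard iterates are holomorphic in $x_0$. So $\tilde h_{j+1}$ is holomorphic. By \eqref{eq:room}, \eqref{eq:first} and \eqref{eq:second}, it is a successor of $\tilde h_j$, with $\tilde\theta_j=\sqrt{\sigma_j}$. All these functions are real at real points.

Let $\rho_{j+1}$ be the largest $\rho\leq e^{-\nu}\rho_j$ such that $|\tilde f_{j+1}|\leq\delta$ in $W[\rho]$. By \eqref{eq:gamma}, $|\nabla\tilde\gamma_{j+1}|\leq\delta/2+o(1)$. We apply Lemma~\ref{l:trap} to the tubes of the solution before step $i$, followed by the new ones. It shows that the new tube is good, and that \eqref{eq:summable} holds for $\tilde f_j$ with a constant independent of $i$. To close the induction we must show that $\rho_{j+1}$ exists and satisfies \eqref{eq:lower}. For this we compare the two families.

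\begin{lemma}\label{l:compare}
Fix $c'\in(0,1]$. Let $i<j\leq2i^4$, assume that $\tilde f_j$ has been constructed, and let $W'$ be a body contained in $U'_j\cap\tilde U'_j$. Then $|f_j-\tilde f_j|=o(1)$ in $(1-c'\nu)W'$, uniformly in $j$ and $W'$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:compare}]
For $i<l\leq j$, let $e_l$ be the supremum of $\tau_l^\beta|u(t_l)-\kappa\tilde v_l^{-\beta}|$ over the real points of $\tilde\Gamma_l(\tilde V'_l)$, and let $e_i=0$. A real point $X_0=(x_0,y_0)$ of $\tilde\Gamma_{l+1}(\tilde V'_{l+1})$ is the center of a real ball of radius $c\tilde w_l$ contained in the base of the lens attached to $x_0$. In this ball, for $t_l\leq t\leq t_{l+1}$, both $u$ and $\hat u^{x_0}$ are positive solutions of \eqref{eq:heat} bounded by $C\tau_l^{-\beta}$. Their difference solves a linear heat equation with a potential of size $O(1/\tau_l)$. By the maximum principle,
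\[
\tau_l^\beta|u-\hat u^{x_0}|\leq e^{C(t-t_l)/\tau_l}\Big(e_l+Ce^{-c\tilde w_l/\sqrt{\tau_l}}\sum_{\alpha=1}^n\cosh\frac{(X-X_0)_\alpha}{\sqrt{\tau_l}}\Big).
\]
Since $\tilde w_l/\sqrt{\tau_l}\geq e^{cl}$, we get $e_{l+1}\leq Ce_l+\exp(-e^{ci})$. There are at most $2i^4$ steps, so $e_l\leq\exp(-e^{ci})$ for all $l\leq j$, with a smaller $c$.

Next let $x\in U'_j\cap\tilde U'_j$ be real, and let $\xi_l=(\gamma_l(x)-\tilde\gamma_l(x))/\sigma_l$, so that $\xi_i=0$. We claim that, for $i<l\leq j$,
\[
|\xi_l|+|f_l(x)-\tilde f_l(x)|\lesssim e_l^{\,c}.
\]
The claim at step $l-1$ and \eqref{eq:gamma} give $|\xi_l|\leq\frac14$. The functions $H_l(x,\cdot)$ and $\tilde H_l(x,\xi_l+\cdot)$ are then bounded in $B_{3/4}$, and they differ by $O(e_l)$ at real points. By Lemma~\ref{l:body}(d), their Taylor coefficients of degree less than $m$ differ by $O(e_l^{\,c})$. In particular $\Pi\tilde H_l(x,\xi_l+\cdot)=O(e_l^{\,c})$, and \eqref{eq:Pi} gives $|\xi_l|\lesssim e_l^{\,c}$. The claim follows.

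Finally, Lemma~\ref{l:body}(d) in $W'$ bounds $|f_j-\tilde f_j|$ on $(1-c'\nu)W'$ by $C\exp(-c\,i^{-C}e^{ci})$, which tends to $0$.
\end{proof}

By \eqref{eq:frec}, a bound at one step improves the bound at the previous step:
\begin{equation}\label{eq:gain}
|f_j|\leq\frac\delta\Lambda+o(1)\ \text{ in }U_{j+1},\qquad|\tilde f_j|\leq\frac\delta\Lambda+o(1)\ \text{ in }\tilde U_{j+1}.
\end{equation}
If \eqref{eq:lower} holds at step $j$, then the body $W'=W[e^\nu\rho^*_{j+1}]$ lies in $\tilde U'_{j+1}$. It also lies in $B_{r_{j+2}/101}\subset U_{j+2}$. By \eqref{eq:gain}, Lemma~\ref{l:compare} and Lemma~\ref{l:body}(a), we have $|\tilde f_{j+1}|\leq\delta$ in $W[\rho^*_{j+1}]$. This is \eqref{eq:lower} at step $j+1$, and the construction is complete.

The same argument works in the opposite direction. We claim that, for $i\leq j<2i^4$,
\begin{equation}\label{eq:converse}
D_r\subset\tilde U_{j+1}\quad\Longrightarrow\quad r_j\geq(1-\nu)^{2(j-i)}r\geq(1-1/i)\,r .
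\end{equation}
Let $s_l=(1-\nu)^{2(l-i)}r$. We have $r_i\geq s_i$, since $\tilde U_{j+1}\subset W$. Suppose that $r_l\geq s_l$ for some $l<j$. As $w_l/r_l=\theta_l\leq\nu$, the body $W'=D_{(1-\nu)s_l}$ lies in $U'_{l+1}\cap\tilde U_{l+2}$. By \eqref{eq:gain} and Lemma~\ref{l:compare}, $|f_{l+1}|\leq\delta$ in $D_{s_{l+1}}$. So $r_{l+1}\geq s_{l+1}$, and \eqref{eq:converse} follows by induction.

Set $\tilde L_j=\ln(\rho_i/\rho_j)$. We have $D_{\rho_jr_i/101}\subset\tilde U_j$, and $L_{j+1}-L_j$ is bounded. So \eqref{eq:lower} and \eqref{eq:converse} give
\begin{equation}\label{eq:close}
|\tilde L_j-(L_j-L_i)|\leq C\qquad\text{for }i\leq j\leq i^4 .
\end{equation}

We can now use the three circles theorem. Let $\nu_j=\tilde L_{j+1}-\tilde L_j\geq\nu$. We claim that
\begin{equation}\label{eq:monotone}
\nu_j\leq(1+Cj^{-3/2})\,\nu_{j+1}\qquad\text{for }i\leq j\leq i^4 .
\end{equation}
This is clear if $\nu_j=\nu$. Otherwise $\sup_{\tilde U_{j+1}}|\tilde f_{j+1}|=\delta$, by maximality of $\rho_{j+1}$. Then \eqref{eq:summable} gives
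\[
\sup_{\tilde U_j}|\tilde f_j|\leq\delta,\qquad
\sup_{\tilde U_{j+1}}|\tilde f_j|\geq\frac\delta\Lambda-\frac C{j^{3/2}},\qquad
\sup_{\tilde U_{j+2}}|\tilde f_j|\leq\frac\delta{\Lambda^2}+\frac C{j^{3/2}}.
\]
By Lemma~\ref{l:body}(c),
\[
\frac{\ln\Lambda-Cj^{-3/2}}{\nu_{j+1}}\leq\frac{\ln\Lambda+Cj^{-3/2}}{\nu_j},
\]
which proves \eqref{eq:monotone}. Multiplying these inequalities and averaging, we obtain
\begin{equation}\label{eq:convex}
\frac{\tilde L_j}{j-i}\leq(1+Ci^{-1/2})\,\frac{\tilde L_J-\tilde L_j}{J-j}\qquad\text{for }i<j<J\leq i^4 .
\end{equation}

We apply \eqref{eq:convex} twice. First take $j=i^2$ and $J=i^4$, and let
\[
\alpha(i)=\frac{L_{i^2}-L_i}{i^2-i}.
\]
By \eqref{eq:close}, for all large $i$,
\[
\alpha(i)\leq(1+Ci^{-1/2})\,\alpha(i^2)+Ci^{-2}.
\]
Our assumption implies that $\alpha(i)\to0$. Iterating along $i,i^2,i^4,\dots$ gives $\alpha(i)\lesssim i^{-2}$. So $L_{i^2}-L_i\leq C$, and $\tilde L_{i^2}\leq C$ by \eqref{eq:close}.

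Next take $j=2i+1$ and $J=i^2$ in \eqref{eq:convex}. This gives $\tilde L_{2i+1}\lesssim1/i$, and so $\rho_{2i+1}\geq1-C/i$. By Lemma~\ref{l:body}(b), $\tilde U_{2i+1}$ contains $(1-Ci^{-c})D_{r_i}$. By \eqref{eq:converse},
\[
r_{2i}\geq(1-Ci^{-c})\,r_i\qquad\text{for all large }i .
\]
The product of these factors along $i,2i,4i,\dots$ is positive. Since $r_j$ is decreasing, Proposition~\ref{p:uc} is proved.

\section{Size of $S\setminus\Sigma$: proof of Theorem~\ref{t:global}}\label{s:dim}

The set $\Sigma$ is relatively open in $S$, so $S\setminus\Sigma$ is closed. It is the countable union of the sets
\[
E_m=\{a\in S\setminus\Sigma\colon a\text{ has order }m\},
\]
and it suffices to treat each of them.

Let $a\in E_m$. If its axis has dimension at most $n-2$, we apply Theorem~\ref{t:axis}. Otherwise the axis is a hyperplane, and the profile is a positive multiple of the $m$-th power of a linear form. Then Theorem~\ref{t:dich} applies, and alternative (ii) holds because $a\notin\Sigma$. In both cases, every tangent set of $E_m$ at $a$ has Hausdorff dimension at most $n-2$. If $n=2$ it is reduced to $\{0\}$. In that case every point of $E_m$ is isolated in $E_m$, so $E_m$ is at most countable.

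For general $n$ we conclude by Federer's argument. Suppose that $\mathcal H^s(E_m)>0$ for some $s>n-2$. By the density theorem for the Hausdorff content $\mathcal H^s_\infty$ \cite[2.10.19]{Fed69}, there are $a\in E_m$, $c>0$ and $\rho_i\to0$ such that the sets
\[
K_i=\{\xi\in\R^n\colon|\xi|\leq1,\ a+\rho_i\xi\in E_m\}
\]
satisfy $\mathcal H^s_\infty(K_i)\geq c$. Along a subsequence, $(E_m-a)/\rho_i$ converges to a tangent set. Its intersection with the closed unit ball is compact and $\mathcal H^s$-null. It can therefore be covered by finitely many open balls whose radii have an arbitrarily small sum of $s$-th powers. These balls cover $K_i$ for large $i$, a contradiction. Hence $E_m$ has dimension at most $n-2$, and Theorem~\ref{t:global} is proved.

\end{document}
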